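\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\rn}{{\mathbf R}^n}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\ve}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cd}{\mathcal D}
\newcommand{\cs}{\mathcal S}
\newcommand{\ce}{\mathcal E}
\newcommand{\cf}{\mathcal F}
\newcommand{\cj}{\mathcal J}
\newcommand{\ch}{\mathcal H}
\newcommand{\E}{\mathbf E}
\newcommand{\V}{\mathbf V}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Sharp bounds for a maximal dyadic sum operator]
{Sharp $L^p$ and weighted bounds for a maximal dyadic sum operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 42A20. Secondary 42B20, 42B25}
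\keywords{Carleson operator, wave packets, $A_p$ weights, entropy}

\begin{abstract}
We show that the best constant in the $L^p(\rn)$ inequality of Grafakos, Tao, and Terwilleger for the maximal dyadic sum operator is comparable to $\max(p,(p-1)^{-3/2})$. The upper bound comes from a weighted inequality in which the power of the $A_p$ constant is optimal for $1<p\le2$ and for $p\ge(3+\sqrt5)/2$, with a logarithmic loss at $p=2$. In dimension one this lowers the known $A_2$ bound for Carleson's operator from $[w]_{A_2}^2$ to $[w]_{A_2}^{3/2}\log(e+[w]_{A_2})$.
\end{abstract}

\maketitle

\section{The constant in the Carleson--Hunt theorem}

By the work of Carleson \cite{Ca} and Hunt \cite{Hu}, the operator
$$
\mathcal C(f)(x)=\sup_{N>0}\Big|\int_{|\xi|\le N}\wh f(\xi)e^{2\pi ix\xi}\,d\xi\Big|
$$
is bounded on $L^p(\mathbf R)$ for $1<p<\infty$. After Fefferman \cite{Fe}, Lacey and Thiele \cite{LT} reduced the case $p=2$ to a bound for a dyadic sum of wave packets, and Pramanik and Terwilleger \cite{PT} carried that bound to $\rn$. Grafakos, Tao, and Terwilleger \cite{GTT} proved that this dyadic sum operator $\cd_r$ is bounded on $L^p(\rn)$, with a constant $C_{n,p}$ that depends neither on the set of tiles nor on the linearizing function. Their distributional estimate gives $C_{n,p}=O((p-1)^{-2})$ as $p\to1$.

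Later progress near $L^1$ has concerned weak type estimates. Di Plinio and Fragkos \cite{DF} showed that $\mathcal C$ maps $L^p$ to $L^{p,\infty}$ with norm $O((p-1)^{-1})$, and the preprint \cite{OA} establishes almost everywhere convergence of Fourier series in $L\log L$. Weighted inequalities for $\mathcal C$ go back to Hunt and Young \cite{HY} and were quantified by Di Plinio and Lerner \cite{DL}. The best published bound known to us is that of \cite{DF},
\begin{equation}\label{old}
\|\mathcal C\|_{L^p(w)\to L^p(w)}\le C_p\,[w]_{A_p}^{\max(p,2)/(p-1)}.
\end{equation}
It is quadratic at $p=2$, superlinear for every $p$, and again corresponds to the growth $(p-1)^{-2}$.

In this article we find the exact order of $C_{n,p}$ in every dimension; the correct exponent at $p=1$ is $3/2$. We deduce this from a weighted inequality for $\cd_r$, which improves \eqref{old} for every $p$. The weighted result falls short of being sharp in two respects: there is a logarithm at $p=2$, and the optimal power remains undetermined for $2<p<(3+\sqrt5)/2$.

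The main new ingredient is Lemma \ref{ent}. It bounds wave packet coefficients along many trees at once by the entropy of the function. The use of noisy observations and relative entropy in the study of Carleson's operator appears in \cite{OA}, although we need no result from there. The second half of our lemma is a localized relative of Chang's lemma \cite{Ch}, in the entropic form of \cite{IMR}. We also use the good cubes of Nazarov, Treil, and Volberg \cite{NTV} and the subgaussian estimate of Chang, Wilson, and Wolff \cite{CWW}. As in \cite{DP}, pointwise estimates outside exceptional sets take the place of the mass lemma.

\section{Reduction to two estimates}

Our notation follows \cite{GTT}. Write $e(t)=e^{2\pi it}$. A \emph{tile} $s=I_s\times\om_s$ is a product of dyadic cubes in $\rn$ with $|I_s||\om_s|=1$. The center and side length of $I_s$ are $c_s$ and $\ell_s$. The children of $\om_s$, in lexicographical order, are $\om_{s(1)},\dots,\om_{s(2^n)}$, and $\zeta_s$ is the center of $\om_{s(1)}$. Fix a nonzero Schwartz function $\phi$ with $\wh\phi\ge0$ supported in $[-1/10,1/10]^n$, and set
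$$
\phi_s(x)=|I_s|^{-1/2}\phi\big((x-c_s)/\ell_s\big)\,e(\zeta_s\cdot x).
$$
Fix $2\le r\le2^n$. For a finite set of tiles $D$, a measurable $N:\rn\to\rn$, and numbers $|\ve_s|\le1$, let
$$
\cd_r(f)=\sum_{s\in D}\ve_s\av{f,\phi_s}\,(\chi_{\om_{s(r)}}\circ N)\,\phi_s .
$$
The operator of \cite{GTT} is the case $\ve_s=1$. Let $C_{n,p}$ be the supremum of its $L^p(\rn)$ norms over all $D$ and $N$.

\begin{theorem}\label{T1}
There are $c,C>0$, depending only on $n$ and $\phi$, such that for all $1<p<\infty$
$$
c\,\max\big(p,(p-1)^{-3/2}\big)\le C_{n,p}\le C\,\max\big(p,(p-1)^{-3/2}\big).
$$
\end{theorem}

Let $\av h_Q$ denote the average of $h$ over $Q$. For a weight $w$ put $\si=w^{1-p'}$ and $[w]_{A_p}=\sup_Q\av w_Q\av\si_Q^{p-1}$, the supremum being over all cubes.

\begin{theorem}\label{T2}
Let $1<p<\infty$, $w\in A_p$, and $K=[w]_{A_p}$. Then
$$
\|\cd_r\|_{L^p(w)\to L^p(w)}\le C(n,p,\phi)\begin{cases}
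K^{\frac3{2(p-1)}}&\text{when }1<p<2,\\
K^{\frac32}\log(e+K)&\text{when }p=2,\\
K^{\frac1p+\frac1{p-1}}&\text{when }2<p<\frac{3+\sqrt5}2,\\
K&\text{when }p\ge\frac{3+\sqrt5}2,
\end{cases}
$$
uniformly in $D$, $N$, and $\ve_s$. No such uniform bound holds with a power of $K$ smaller than $\max\big(1,\frac3{2(p-1)}\big)$.
\end{theorem}

Since $L^p(w)$ contains no copy of $c_0$, the series over an infinite set of tiles converges unconditionally and obeys the same bounds. We prove the upper bound of Theorem \ref{T2} first, and the remaining assertions in Section \ref{sharp}. Until then implicit constants depend on $n,p,\phi$ only. We often use that
\begin{equation}\label{lac}
\frac1{10\ell_s}\le|\zeta-\xi|\le\frac{\sqrt n}{\ell_s}\qquad\text{for }\zeta\in\supp\wh{\phi_s},\ \xi\in\om_{s(r)}.
\end{equation}
Fix $B>4np'$ and $A=4B+2n+2$, and put
$$
\tau_s(x)=1+|x-c_s|/\ell_s,\qquad\psi_s=\psi_{I_s}=\tau_s^{-A}.
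$$
We have to estimate $\av{\cd_r(f),g}$ for nonzero bounded $f,g$ with compact support and $\|f\|_{L^p(w)}=\|g\|_{L^{p'}(\si)}=1$. Splitting $D$, we assume that the numbers $\log_2\ell_s$ are congruent modulo $2\nu$, where the integer $\nu=\nu(n)$ is chosen in Section \ref{entproof}.

\subsection*{A random grid}
Let the supports of $f,g$ and all the $I_s$ lie in $[-2^{k-2},2^{k-2}]^n$. Let $R_0$ be the translate of $[-2^k,2^k)^n$ by a uniformly random point of $[0,2^{k-1})^n$. The cubes obtained from $R_0$ by repeated bisection are called \emph{grid cubes}. We write $\ell(Q)$ for the side of $Q$, $Q^{(j)}$ for its $j$th ancestor in $R_0$, and $M$ for the grid maximal operator. Let $Q_s$ be the grid cube of side $\ell_s$ containing $c_s$. Grid cubes $Q_s$ and dyadic cubes $I_s$ determine each other.

Call $s$ \emph{good} if $\dist(c_s,\partial Q)\ge(\ell_s\ell(Q))^{1/2}$ for all grid cubes with $\ell(Q)\ge C_n\ell_s$. For large $C_n$ each tile is good with probability at least $1/2$. Dividing $\ve_s$ by this probability, we write $\cd_r$ as an average of sums over good tiles with coefficients at most $2$. We may therefore fix the grid and assume that all tiles are good. In particular
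\begin{equation}\label{good}
\tau_s(x)\gtrsim2^{j/2}\qquad\text{when }x\notin Q_s^{(j)}.
\end{equation}

\subsection*{Majorants}
Let $p_1=(1+p)/2$, and let $M_\si$ be the grid maximal operator for the measure $\si\,dx$. Define $u=\si u_0$ on $R_0$ by
$$
u_0^{p_1}=\sum_{m\ge0}\big(2\|M_\si\|_{L^{p/p_1}(\si)}\big)^{-m}M_\si^m\big((|f|/\si)^{p_1}\big).
$$
Then $|f|\le u$, $\|u\|_{L^p(w)}\lesssim1$, and $\av{u_0^{p_1}\si}_Q\lesssim\av\si_Q\inf_Qu_0^{p_1}$. Put $L=CK^{1/(p-1)}$ with $C$ large. For grid cubes $Q\subset R$ we have
\begin{equation}\label{rh}
\frac{u(Q)}{\si(Q)}\gtrsim\frac{u(R)}{\si(R)},\qquad
\av{u^{1+1/L}}_Q\lesssim\av u_Q^{1+1/L}.
\end{equation}
The first inequality is immediate. For the second let $\delta=1/L$ and $b=(p_1/(1+\delta))'$. H\"older's inequality gives
$$
\av{u^{1+\delta}}_Q\le\av{u_0^{p_1}\si}_Q^{(1+\delta)/p_1}\av{\si^{1+\delta b}}_Q^{1/b}\lesssim\big(\av\si_Q\inf_Qu_0\big)^{1+\delta}.
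$$
Here we used the sharp reverse H\"older inequality \cite{HP}: $\av{\si^{1+\epsilon}}_Q\lesssim\av\si_Q^{1+\epsilon}$ for $\epsilon\le c_n/[\si]_{A_{p'}}$, where $[\si]_{A_{p'}}=K^{1/(p-1)}$.

In the same way we find $v\ge|g|$ with $\|v\|_{L^{p'}(\si)}\lesssim1$ which satisfies \eqref{rh} with $w$ and $CK$ in place of $\si$ and $L$. As $M$ has norm at most $1+L$ on $L^{1+1/L}$,
\begin{equation}\label{ainf}
\int_RM(u\chi_R)\lesssim L\,u(R),\qquad\int_RM(v\chi_R)\lesssim K\,v(R).
\end{equation}

\subsection*{Generations}
Let $\la(Q)=\max_{j\ge0}2^{-jB}\av u_{Q^{(j)}}$. Let $\cj(Q)$ be the partition of $Q$ into the maximal grid cubes $J$ for which
$$
\av u_J>4\la(Q),\quad\text{or}\quad\av v_J>4\av v_Q,\quad\text{or}\quad\ell(J)<\min_{s\in D}\ell_s.
$$
Let $\cs$ be the smallest family that contains $R_0$ and, with each $Q$, all $J\in\cj(Q)$ of side at least $\min\ell_s$. These $J$ fill at most half of $Q$, so $\sum_{Q\in\cs,\,Q\subset R}|Q|\le2|R|$. By \eqref{ainf}, for every grid cube $R$,
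\begin{equation}\label{triv}
\sum_{Q\in\cs,\,Q\subset R}\la(Q)|Q|\lesssim L\,\la(R)|R|.
\end{equation}

For $Q\in\cs$ let $P_Q$ consist of the tiles $s\in D$ such that $Q_s$ lies in $Q$ but in no member of $\cj(Q)$. These sets partition $D$. By \eqref{good} and the stopping conditions,
\begin{equation}\label{stop}
\int u\,\psi_s\lesssim\la(Q)|I_s|,\qquad\int_Qv\,\psi_s\lesssim\av v_Q|I_s|,\qquad v(J)\lesssim\av v_Q|J|
\end{equation}
for $s\in P_Q$ and $J\in\cj(Q)$. Let $T_Q$ be the part of $\cd_r$ coming from $P_Q$, and set
$$
\Theta_Q=\frac1{\la(Q)\,v(Q)}\int_Qv\,|T_Qf|.
$$
We shall find a constant $\theta_0$ such that, for all $\theta\ge\theta_0$ and all grid cubes $R$,
\begin{equation}\label{A}
\sum_{Q\in\cs,\ Q\subset R,\ \Theta_Q\ge\theta}v(Q)\lesssim\frac L\theta\,v(R)
\end{equation}
and
\begin{equation}\label{B}
\sum_{Q\in\cs,\ Q\subset R,\ \Theta_Q\ge\theta}\la(Q)|Q|\lesssim\Big(\frac L\theta\Big)^2\la(R)|R|.
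\end{equation}
To see that these two estimates suffice, we use a variant of the mixed $A_p$--$A_\infty$ bound for sparse operators. Its proof follows \cite{HL}.

\begin{lemma}\label{wt}
Let $\cf$ be a finite family of grid cubes and $0\le y_Q\le1$. Suppose that for all $R\in\cf$, summing over $Q\in\cf$ with $Q\subset R$,
$$
\sum|Q|\le C_0|R|,\qquad\sum y_Qu(Q)\le C_u\,u(R),\qquad\sum y_Qv(Q)\le C_v\,v(R).
$$
Then $\sum_{Q\in\cf}y_Q\av u_Qv(Q)\lesssim C_0K^{1/p}\big(C_u^{1/p}+C_v^{1/p'}\big)$.
\end{lemma}

\begin{proof}
By \cite[Proposition 2.2]{COV}, for $z_Q\ge0$,
$$
\Big\|\sum z_Q\chi_Q\Big\|_{L^p(w)}^p\lesssim\sum_Qz_Qw(Q)\Big(\frac1{w(Q)}\sum_{Q'\subset Q}z_{Q'}w(Q')\Big)^{p-1}.
$$
The product $\av\si_Q\av w_Q$ is at most $K^{1/(p-1)}\av w_Q^{(p-2)/(p-1)}$ if $p\ge2$, and at most $K\av\si_Q^{2-p}$ if $p<2$. The powers of the averages lie in $[0,1)$. By Kolmogorov's inequality, $\sum_{Q'\subset Q}\av\si_{Q'}w(Q')$ is therefore bounded by $CC_0|Q|$ times the respective expression. Hence for every $\cf'\subset\cf$
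\begin{equation}\label{test}
\Big\|\sum_{Q\in\cf'}y_Q\av\si_Q\chi_Q\Big\|_{L^p(w)}\lesssim C_0K^{1/p}\Big(\sum_{Q\in\cf'}y_Q\si(Q)\Big)^{1/p}.
\end{equation}

Put $a_Q=u(Q)/\si(Q)$ and $b_Q=v(Q)/w(Q)$. Choose principal cubes in $\cf$ for $a$, starting from the maximal cubes and stopping whenever $a_Q$ has more than doubled. Let $\pi_a(Q)$ be the smallest one containing $Q$, and define $\pi_b$ likewise. As usual $\sum a_F^p\si(F)\lesssim1$ and $\sum b_G^{p'}w(G)\lesssim1$ over the respective principal cubes. By \eqref{rh} we have $a_Q\approx a_{\pi_a(Q)}$, so
$$
\sum_Qy_Qa_Q^p\si(Q)\lesssim\sum_Fa_F^{p-1}\sum_{Q\subset F}y_Qu(Q)\lesssim C_u.
$$
Group the cubes with $\pi_b(Q)\subset\pi_a(Q)$ according to $G=\pi_b(Q)$. The cube $\pi_a(Q)$ is the same throughout a group, so by \eqref{test} the group contributes at most
$$
CC_0K^{1/p}\,b_Gw(G)^{1/p'}\Big(\sum_{Q\text{ in the group}}y_Qa_Q^p\si(Q)\Big)^{1/p}.
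$$
H\"older's inequality gives the total $CC_0K^{1/p}C_u^{1/p}$. The other cubes are treated symmetrically, since $[\si]_{A_{p'}}^{1/p'}=K^{1/p}$.
\end{proof}

By \eqref{good} and \eqref{stop}, $|T_Qf|\lesssim2^{-mB}\la(Q)$ on $Q^{(m)}\setminus Q^{(m-1)}$. Thus
$$
|\av{\cd_r(f),g}|\lesssim\sum_{Q\in\cs}\sum_{j,m\ge0}2^{-(j+m)B}\av u_{Q^{(j)}}v(Q^{(m)})+\sum_{\Theta_Q\ge\theta_0}\Theta_Q\la(Q)v(Q).
$$
In the first sum fix $j,m$ and let $i=\max(j,m)$. Replace both cubes by $Q^{(i)}$, at the cost of $2^{in}$. Each cube then occurs at most $2^{in}$ times. By \eqref{ainf}, Lemma \ref{wt} applies to $\{Q^{(i)}\}$ with $y=1$, $C_0\lesssim2^{in}$, $C_u\lesssim2^{in}L$, and $C_v\lesssim2^{in}K$. As $B>4n$, the first sum is $O(L+K)$.

In the second sum $\Theta_Q\lesssim L$ by \eqref{A}. Fix $\theta$ and $j$, and consider the $Q$ with $\theta\le\Theta_Q<2\theta$ and $\la(Q)=2^{-jB}\av u_{Q^{(j)}}$. Let $\cf$ consist of their $j$th ancestors. For $F\in\cf$ let $y_Fv(F)$ be the sum of $v(Q)$ over those of the cubes that have $Q^{(j)}=F$. Note that $\la(F)=\av u_F$ on $\cf$. By \eqref{triv}, \eqref{A}, and \eqref{B}, Lemma \ref{wt} applies with
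$$
C_0\lesssim2^{jn},\qquad C_u\lesssim2^{j(B+n)}\min(L,L^2/\theta^2),\qquad C_v\lesssim L/\theta.
$$
The factor $2^{-jB}$ makes the sum over $j$ converge, because $B/p'>2n$. So the second sum is at most a constant times
$$
K^{1/p}\sum_{\theta=2^i\theta_0\lesssim L}\Big(\theta\min(L,L^2/\theta^2)^{1/p}+\theta^{1/p}L^{1/p'}\Big).
$$
The sum over $\theta$ is $O(L^{1/2+1/p})$ for $p<2$, $O(L\log(e+L))$ for $p=2$, and $O(L)$ for $p>2$. Since $L\approx K^{1/(p-1)}$, these are the bounds of Theorem \ref{T2}.

\section{A single generation}

Write $s<t$ if $I_s\subset I_t$ and $\om_t\subset\om_s$. A \emph{tree} with top $t$ is a set of tiles $s<t$. For a sequence $a=(a_s)$ and $P\subset D$ let $\alpha_s=|a_s||I_s|^{-1/2}$, and define the energy by
$$
\ce(a;P)^2=\sup_{\xi\in\rn,\ I\text{ dyadic}}\ \frac1{|I|}\sum_{s\in P,\ I_s\subset I,\ \xi\in\om_{s(r)}}|a_s|^2.
$$
This is the usual supremum over $r$-trees. When $a_s=\av{h,\phi_s}$ we write $\ce(h;P)$.

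\begin{lemma}\label{energy}
Let $h\in L^2(\rn)$.

{\rm(i)} $P$ is the union of a set of energy at most $\frac12\ce(h;P)$ and of trees whose tops satisfy $\sum|I_t|\lesssim\ce(h;P)^{-2}\|h\|_2^2$.

{\rm(ii)} $\ce(h;P)\lesssim\max_{s\in P}|I_s|^{-1}\int|h|\psi_s$.
\end{lemma}

\begin{proof}
Part (i) is \cite[Lemma 2]{PT}, in the form used in \cite{GTT}. Part (ii) is standard; we recall the argument. Let $\beta$ be the right side, fix $\xi$, and consider only tiles of $P$ with $\xi\in\om_{s(r)}$. By \eqref{lac}, the $e(-\xi\cdot x)\phi_s$ are bumps of mean zero adapted to distinct dyadic cubes. For such a tile $t$, the square function $(\sum_{I_s\subset I_t}\alpha_s^2\chi_{I_s})^{1/2}$ is thus of weak type $(1,1)$. The part of $h$ outside $3I_t$ contributes $O(\beta\ell_s/\ell_t)$ to $\alpha_s$. So the square function is $O(\beta)$ on half of $I_t$, for every $t$, and the John--Nirenberg iteration yields $\sum_{I_s\subset I_t}|a_s|^2\lesssim\beta^2|I_t|$.
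\end{proof}

Splitting a tree at its maximal tiles, we may always assume that tops belong to their trees.

Fix $Q\in\cs$ and $P\subset P_Q$, and suppose $\alpha:=\max_P\alpha_s\le\ce(a;P)\le\beta$. For $x\in Q$ let $J(x)$ be the member of $\cj(Q)$ containing $x$. Put
$$
G_\xi=\sum_{s\in P,\ \xi\in\om_{s(r)}}a_s\phi_s,\qquad m_\xi(I)=\av{e(-\xi\cdot x)G_\xi}_I.
$$
Then $m_\xi$ is a martingale on the grid. Let $\Delta_\xi(I)$ be the largest value of $|m_\xi(I')-m_\xi(I)|$ over the children $I'$ of $I$. In the next displays the sums run over the tiles of $G_\xi$. For $x\in I$ we claim that
\begin{multline}\label{mart}
\Delta_\xi(I)+\Big|m_\xi(I)-e(-\xi\cdot x)\sum_{\ell_s>\ell(I)}a_s\phi_s(x)\Big|\\
\lesssim\sum_s\min\Big(\frac{\ell(I)}{\ell_s},\frac{\ell_s}{\ell(I)}\Big)\alpha_s\psi_s(x)\lesssim\alpha.
\end{multline}
For $\ell_s>\ell(I)$ use the gradient of $e(-\xi\cdot x)\phi_s$. For $\ell_s\le\ell(I)$ use its vanishing mean. Its integral over $I'$, where $I'$ is $I$ or a child of $I$, is $O(|I_s|^{1/2}d^{-2A})$ with $d=1+\dist(c_s,\partial I')/\ell_s$, and $\tau_s(x)\lesssim d^2$ because $s$ is good.

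By \eqref{good}, the tiles with $\ell_s\le\ell(I)$ and $Q_s\not\subset I$ satisfy $\sum\psi_s(x)\lesssim1$ on $I$. Taking $I=J(x)$ and using \eqref{mart}, we get
\begin{equation}\label{pt}
\sum_{\ell_s\le\ell(J(x))}|a_s\phi_s(x)|+\big|e(-\xi\cdot x)G_\xi(x)-m_\xi(J(x))\big|+|m_\xi(Q)|\lesssim\alpha.
\end{equation}
Let $I\subset Q$ be a grid cube which is a union of members of $\cj(Q)$. For $x\in I$ set
$$
m^*_{\xi,I}(x)=\max_{J(x)\subset I'\subset I}|m_\xi(I')-m_\xi(I)|,\qquad
S_{\xi,I}(x)^2=\sum_{J(x)\subsetneq I'\subset I}\Delta_\xi(I')^2.
$$
Both are constant on the cubes of $\cj(Q)$. The preceding remark, \eqref{mart}, and the Cauchy--Schwarz inequality give
\begin{equation}\label{sq}
S_{\xi,I}(x)^2\lesssim\alpha^2+\sum_{Q_s\subset I}\alpha_s^2\psi_s(x).
\end{equation}
The average of the right side over $I$ is $O(\beta^2)$, for every $I$. The John--Nirenberg inequality and the maximal form of Hoeffding's inequality for martingales show that for $y,z>0$
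\begin{equation}\label{jn}
\big|\{m^*_{\xi,I}>C\beta z\}\big|+\big|\{m^*_{\xi,I}>yS_{\xi,I}^2+2z/y\}\big|\lesssim e^{-z}|I|.
\end{equation}

\begin{lemma}\label{lab}
Let $P\subset P_Q$ be a union of trees with $\sum|I_t|\le e^\La|Q|$, $\La\ge1$. There are grid cubes $R_t\subset Q$, each a union of members of $\cj(Q)$, frequencies $\xi_t$, and disjoint sets $E_t\subset R_t$, all independent of $a$, with the following properties.

{\rm(i)} $\sum|R_t|\le e^{C\La}|Q|$. For $x\in E_t$, the points $N(x)$ and $\xi_t$ lie in one dyadic cube of side $1/(2\ell(J(x)))$.

{\rm(ii)} For measurable $X\subset Q$,
$$
\int_Xv\,|G_{N(x)}(x)|\,dx\lesssim\beta\Big(v(Q)+\La\,v\big(X\cap{\textstyle\bigcup_t}E_t\big)\Big).
$$

{\rm(iii)} With $P(t)=\{s\in P:Q_s\subset R_t,\ \xi_t\in\om_{s(r)}\}$,
$$
\int_Qv\,|G_{N(x)}(x)|\,dx\lesssim(\La v(Q))^{\frac12}\Big(\alpha^2v(Q)+\sum_t\sum_{s\in P(t)}\alpha_s^2\int_{E_t}v\,\psi_s\Big)^{\frac12}.
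$$
\end{lemma}

\begin{proof}
Let $\xi_t\in\om_t$, and let $R_t$ be the ancestor of $Q_t$ of order $k=\lceil C\La\rceil$, or $Q$ if that is smaller. On $Q\setminus R_t$ we have $\sum_{s<t}|a_s\phi_s|\lesssim\alpha2^{-k/2}\psi_t$ by \eqref{good}. By \eqref{stop}, the sum $F$ of these errors over all $t$ has $\int_QvF\lesssim\alpha v(Q)$.

Given $x\in Q$, consider the pairs $(s,t)$ with $s\in P$, $s<t$, $x\in R_t$, and $N(x)\in\om_{s(r)}$. If there is none, then $|G_{N(x)}(x)|\le F(x)$. Otherwise choose one with $\ell_s$ maximal. The tiles $s'$ of $G_{N(x)}$ with $\ell_{s'}>\ell_s$ are accounted for in $F(x)$, and those with $\ell_{s'}=\ell_s$ contribute $O(\alpha)$. For $\ell_{s'}<\ell_s$ we have $N(x)\in\om_{s'(r)}$ exactly when $\xi_t\in\om_{s'(r)}$, since both points lie in $\om_s$. If $\ell_s\le\ell(J(x))$, these last tiles contribute $O(\alpha)$ by \eqref{pt}. If $\ell_s>\ell(J(x))$, put $x$ in $E_t$. Then (i) holds, and \eqref{mart} and \eqref{pt} give
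$$
|G_{N(x)}(x)|\lesssim\alpha+F(x)+\sum_t\chi_{E_t}(x)\,m^*_{\xi_t,R_t}(x).
$$

Fix $y>0$, and let $Z$ be either of the functions
$$
\max_t\frac{m^*_{\xi_t,R_t}}{C\beta},\qquad\max_t\tfrac12\big(y\,m^*_{\xi_t,R_t}-y^2S^2_{\xi_t,R_t}\big)_+,
$$
where each term is extended by zero outside $R_t$. By \eqref{jn}, $|\{Z>z\}|\lesssim e^{C\La-z}|Q|$. Since $Z$ is constant on the cubes of $\cj(Q)$, \eqref{stop} gives $\int_Qv\,(Z-C\La)_+\lesssim v(Q)$. The first choice of $Z$ proves (ii). The second gives
$$
\sum_t\int_{E_t}v\,m^*_{\xi_t,R_t}\lesssim y\sum_t\int_{E_t}v\,S^2_{\xi_t,R_t}+\La v(Q)/y,
$$
and (iii) follows from \eqref{sq} on optimizing $y$.
\end{proof}

We now split $f$ according to the height of $u$. For $j\in\mathbf Z$ let $f_j$ be the restriction of $f$ to $\{e^{(j-1)L}<u\le e^{jL}\}$. For a grid cube $Q$ define $i=i(Q)$ by $e^{(i-1)L}<\la(Q)\le e^{iL}$, and put
$$
\beta_j(Q)=2^{-|j-i|}\la(Q),\qquad\La_j(Q)=2(1+|j-i|)L.
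$$
Writing $\beta$ and $\La$ for these numbers, we have
\begin{equation}\label{fj}
|f_j|\le e^\La\beta,\qquad\int_Q|f_j|\lesssim\beta|Q|,\qquad\int|f_j|\psi_s\lesssim\beta|I_s|,
\end{equation}
the last for $Q\in\cs$ and $s\in P_Q$. The first inequality is clear. For $j\le i$ the other two follow from $|f_j|\le\min(u,e^{jL})$. For $j>i$, \eqref{rh} gives $\av{|f_j|}_I\lesssim e^{-j}\av u_I^{1+1/L}$ on every grid cube $I$. We apply this to $Q$, and to the cubes $Q_s^{(m)}$, on which the average of $u$ is at most $4\cdot2^{mB}\la(Q)$, and we sum using \eqref{good}.

Let $Q\in\cs$ and $|h|\le|f_j|$. By \eqref{good} and \eqref{fj},
\begin{equation}\label{loc}
|I_s|^{-1/2}|\av{h\chi_{Q^c},\phi_s}|\lesssim\beta\,(\ell_s/\ell(Q))^{1/2},\qquad s\in P_Q.
\end{equation}
Thus changing $h$ outside $Q$ changes any subsum of $T_Qh$ by $O(\beta)$ pointwise.

Apply Lemma \ref{energy} repeatedly to $h\chi_Q$, whose $L^2$ norm is at most $e^\La\beta|Q|^{1/2}$. Apart from tiles with zero coefficient, $P_Q$ splits into sets $P^m$, $m\ge0$, of energy $O(2^{-m}\beta)$, each a union of trees with $\sum|I_t|\lesssim4^me^{2\La}|Q|$. By Lemma \ref{lab}(ii), a set with $m>\La$ contributes $O(m2^{-m}\beta v(Q))$ to $\int_Qv|T_Q(h\chi_Q)|$. Let $T_Q^\sharp$ be the part of $T_Q$ coming from $P_Q^\sharp=\bigcup_{m\le\La}P^m$. Then
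\begin{equation}\label{high}
\int_Qv\,|T_Qh-T_Q^\sharp h|\lesssim\beta v(Q),
\end{equation}
and Lemma \ref{lab} applies to $P_Q^\sharp$ with $C\La$ in place of $\La$.

\section{The proof of estimate (\ref{A})}

For a grid cube $I$ and $x\in I$, let $\om_I(x)$ be the dyadic cube of side $1/(2\ell(I))$ containing $N(x)$. For $\La'\ge1$ define
\begin{gather*}
\rho_I(x)=\frac{v(I\cap\{N\in\om_I(x)\})}{v(I)},\qquad
\iota_I=\min\Big(\log\frac1{\rho_I},\La'\Big),\\
\ch_{\La'}(I)=\int_Iv\,\iota_I,\qquad
\partial\ch_{\La'}(Q)=\ch_{\La'}(Q)-\sum_{J\in\cj(Q)}\ch_{\La'}(J).
\end{gather*}
The function $\rho\min(\log(1/\rho),\La')$ is concave and subadditive, and $\om_J(x)\supset\om_Q(x)$ for $J\subset Q$. Hence $\partial\ch_{\La'}(Q)\ge0$, and by telescoping
\begin{equation}\label{tel}
\sum_{Q\in\cs,\,Q\subset R}\partial\ch_{\La'}(Q)\le\La'v(R).
\end{equation}

Fix $Q\in\cs$. For $x\in Q$ write $J=J(x)$ and
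$$
\rho'(x)=v(J\cap\{N\in\om_Q(x)\})/v(J)\le\rho_J(x).
$$
We have $(\iota_J-\iota_Q)_+\le\rho_Q/\rho'$ and $\int_Jv\rho_Q/\rho'\le v(J)$. Therefore
\begin{equation}\label{pos}
\int_Qv\,(\iota_Q-\iota_{J})_+\le v(Q)+\partial\ch_{\La'}(Q).
\end{equation}
Take $h=f_j$, $P=P_Q^\sharp$, $a_s=\ve_s\av{h,\phi_s}$, and $\La'=C'\La$ with $C'$ large. The energy is $O(\beta)$ by Lemma \ref{energy}(ii). We claim that
\begin{equation}\label{gbound}
\int_Qv\,|T_Q^\sharp h|\lesssim\beta\big(v(Q)+\partial\ch_{\La'}(Q)\big).
\end{equation}

First consider the set where $\rho_Q\ge e^{-\La'}$. The function $G_{N(x)}$ depends only on $\om=\om_Q(x)$. By \eqref{pt} its modulus at $x$ is at most $C\beta+m^*_\om(x)$, where $m^*_\om=m^*_{\xi,Q}$ for a fixed $\xi\in\om$. Use the elementary inequality
$$
\frac{c\,m_\om^*}\beta\le\log\frac{\rho'}{\rho_Q}+\frac{\rho_Q}{\rho'}\exp\Big(\frac{c\,m_\om^*}\beta\Big).
$$
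On our set the first term is at most $(\iota_Q-\iota_J)_+$. The integral of the second against $v$ is at most
$$
\sum_\om\frac{v(Q\cap\{N\in\om\})}{v(Q)}\int_Qv\exp(c\,m_\om^*/\beta),
$$
which is $O(v(Q))$ for small $c$, by \eqref{jn} and \eqref{stop}.

Next let $X_1$ be the set where $\rho_Q<e^{-\La'}$ and $\rho_J\ge e^{-\La'/2}$, and let $X_2$ be the set where $\rho_J<e^{-\La'/2}$. On $X_1$ we have $\iota_Q-\iota_J\ge\La'/2$, so \eqref{pos} bounds $\La v(X_1)$. By Lemma \ref{lab}(i), $v(X_2\cap E_t\cap J)\le e^{-\La'/2}v(J)$ for each $J\in\cj(Q)$. Hence
$$
\La\,v\big(X_2\cap{\textstyle\bigcup_t}E_t\big)\lesssim\La e^{-\La'/2}\av v_Q\sum_t|R_t|\lesssim v(Q).
$$
Lemma \ref{lab}(ii), applied to $X_1\cup X_2$, completes the proof of \eqref{gbound}.

Summing \eqref{high} and \eqref{gbound} over $j$ gives
$$
\Theta_Qv(Q)\lesssim v(Q)+\sum_{m\ge0}2^{-m}\,\partial\ch_{2C'(m+1)L}(Q).
$$
When $\Theta_Q\ge\theta_0$ with $\theta_0$ large, the first term is absorbed on the left. Now \eqref{A} follows from \eqref{tel}.

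\section{The proof of estimate (\ref{B})}

The next lemma is proved in Section \ref{entproof}. Sums over $I$ run over time projections of tiles of $P$, and a maximum over the empty set is zero.

\begin{lemma}\label{ent}
Let $h\ge0$ be bounded, nonzero, and supported in a cube $R$. Let $P\subset D$ consist of tiles with $\ell_s\le\ell(R)$, and let $\eta>0$. Put
$$
H=\|h\|_1\log\Big(e+\frac{\|h\|_\infty|R|}{\|h\|_1}\Big),\quad
\mu(I)=\int h\,\psi_I,\quad
d_s=\frac{|I_s|^{1/2}|\av{h,\phi_s}|}{\mu(I_s)}.
$$

{\rm(i)} Let $\mathcal L$ be a finite set of pairs $(I_{s'},\xi)$ with $s'\in P$, $\xi\in\rn$. Call $s\in P$ covered if for one such pair $\xi\in\om_{s(r)}$ and $Q_s\subset Q_{s'}$. Then
$$
\sum_I\mu(I)\max_{s\text{ covered},\ I_s=I}\min(d_s,\eta)^2\lesssim H+\eta^2\sum_{(I,\xi)\in\mathcal L}\mu(I).
$$

{\rm(ii)} For $s\in P$ let $\kappa_s$ be the maximum of $\psi_{s'}(c_s)$ over the $s'\in P$ with $d_{s'}>\eta$ and $\om_{s'}\subset\om_{s(r)}$. Then
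$$
\sum_I\mu(I)\max_{d_s>\eta,\ I_s=I}\kappa_s\lesssim H/\eta^2.
$$
\end{lemma}

Fix $R$, and let $\cs'$ be the family of cubes in \eqref{B}. Fix $j$, and let $h$ be the positive or negative part of the real or imaginary part of $f_j\chi_R$. We may assume $h\neq0$. Apply Lemma \ref{ent} with $P=\bigcup_{Q\in\cs'}P_Q$. Abbreviate $\beta_Q=\beta_j(Q)$ and $\La_Q=\La_j(Q)$, and put
$$
\Sigma_0=\sum_{Q\in\cs'}\beta_Q|Q|,\qquad\Sigma_1=\sum_{Q\in\cs'}\La_Q\beta_Q|Q|.
$$
We shall prove
\begin{equation}\label{fbound}
\sum_{Q\in\cs'}\frac1{\av v_Q}\int_Qv\,|T_Qh|\lesssim\Sigma_0+(\Sigma_1H)^{1/2}.
\end{equation}
By \eqref{high} we may replace $T_Q$ by $T_Q^\sharp$. Let $a_s=\ve_s\av{h,\phi_s}$. For $s\in P_Q$ we have
$$
d_s\lesssim1,\qquad\mu(I_s)\lesssim\beta_Q|I_s|,\qquad\alpha_s\le d_s\mu(I_s)/|I_s|.
$$
Set $\eta=(H/\Sigma_1)^{1/2}$. We treat the tiles with $d_s>\eta$ and those with $d_s\le\eta$ separately.

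\subsection*{Large coefficients}
Let $\eta'=2^m\eta$ with $m\ge0$, and define $\kappa_s$ with the threshold $\eta'$. Fix $x\in Q$, and consider the $s\in P_Q^\sharp$ with $\eta'<d_s\le2\eta'$ and $N(x)\in\om_{s(r)}$. Group them according to the $i$ for which $2^i\le\tau_s(x)<2^{i+1}$. In each group, $O(2^{in})$ tiles have the largest side length. If $s'$ is one of these and $s$ is a smaller tile of the group, then $\om_{s'}\subset\om_{s(r)}$ and $|c_s-c_{s'}|\lesssim2^i\ell_{s'}$. So $\kappa_s\gtrsim2^{-iA}$. Since $|\phi_s|\lesssim|I_s|^{-1/2}\tau_s^{-2A}$, we obtain
$$
\sum|a_s\phi_s(x)|\lesssim\eta'\beta_Q+\eta'\sum\frac{\mu(I_s)}{|I_s|}\,\kappa_s\psi_s(x).
$$
Each cube $I$ carries at most one tile in this sum. Integrate using \eqref{stop}, sum over $Q$, and apply Lemma \ref{ent}(ii). The contribution to \eqref{fbound} is $O(\eta'\Sigma_0+H/\eta')$. Summing over $\eta\le\eta'\lesssim1$ gives $O(\Sigma_0+H/\eta)$, as required.

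\subsection*{Small coefficients}
Let $R_t$, $\xi_t$, $E_t$, and $P(t)$ be given by Lemma \ref{lab} for $P_Q^\sharp$. For $s\in P_Q$ define
$$
\pi(I_s,t)=\frac c{\av v_Q|I_s|}\int_{E_t}v\,\psi_s.
$$
By \eqref{stop} we can choose $c$ so that $\sum_t\pi(I,t)\le1/2$ for each $I$. Apply Lemma \ref{lab}(iii) to the sequence $a_s\chi_{\{d_s\le\eta\}}$, and use the Cauchy--Schwarz inequality in $Q$. The contribution to \eqref{fbound} is at most $C\Sigma_1^{1/2}(\eta^2\Sigma_0+W)^{1/2}$, where
$$
W=\sum_{Q\in\cs'}\sum_t\sum_{s\in P(t)}\pi(I_s,t)\,\mu(I_s)\min(d_s,\eta)^2.
$$
It remains to show that $W\lesssim H+\eta^2\Sigma_1$.

We choose $\mathcal L$ at random. Let $z_t$ be independent and uniform on $[0,1]$. Among the tiles $s\in P(t)$ with $\pi(I_s,t)\ge z_t$, take those for which $Q_s$ is maximal, and put $(I_s,\xi_t)$ in $\mathcal L$. Then every $s\in P(t)$ with $\pi(I_s,t)\ge z_t$ is covered. For fixed $I$, the probability that $z_t\le\pi(I,t)$ holds for a given $t$ and for no other is at least $\pi(I,t)/2$. Thus $W/2$ is at most the expectation of the left side in Lemma \ref{ent}(i).

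To estimate the right side, put $y_t=v(E_t)/\av v_Q$, so that $\sum_ty_t\le|Q|$. By \eqref{good}, $\pi(I_s,t)\lesssim\av v_Q^{-1}\inf_{Q_s}M(v\chi_{E_t})$. The disjoint cubes chosen for $t$ therefore have total measure $O(\min(|R_t|,y_t/z_t))$. Splitting the integral in $z_t$ at $e^{-C\La_Q}$, we find
$$
\sum_t\int_0^1\min(|R_t|,y_t/z)\,dz\le\sum_t\big(e^{-C\La_Q}|R_t|+C\La_Qy_t\big)\lesssim\La_Q|Q|.
$$
Hence the expectation of $\sum_{\mathcal L}\mu(I)$ is $O(\Sigma_1)$. This proves \eqref{fbound}.

\medskip
Now let $\Sigma$ be the left side of \eqref{B}. The sum of $\Sigma_0$ over $j$ is $O(\Sigma)$, and $\Sigma_1\lesssim L\Sigma$ for each $j$. By \eqref{fj}, $H\lesssim\La_j(R)\beta_j(R)|R|$, so the sum of $H^{1/2}$ over $j$ is $O((L\la(R)|R|)^{1/2})$. The part of $f_j$ outside $R$ is handled by \eqref{loc}. Altogether
$$
\theta\,\Sigma\le\sum_{Q\in\cs'}\frac1{\av v_Q}\int_Qv\,|T_Qf|\lesssim\Sigma+L\big(\Sigma\,\la(R)|R|\big)^{1/2},
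$$
which gives \eqref{B} for $\theta\ge\theta_0$.

\section{The proof of Lemma \ref{ent}}\label{entproof}

We observe a point $x$ through its approximate position and through noisy values of finitely many phases $\xi\cdot x$. As the observations improve, the entropy of the conditional expectation of $h$ increases, by $O(H)$ in total. A wave packet coefficient at a frequency near an observed one forces an increase, except at a few bad scales.

Let $\ell_k=2^{-2\nu k}\ell_0$, $0\le k<k_*$, include all side lengths occurring in $P$, where $2^{-2\nu}\ell(R)<\ell_0\le\ell(R)$. Put $\delta_k=2^\nu\ell_k$ for $k\le k_*$, so that $\delta_{k+1}=2^{-\nu}\ell_k$. Take independent random variables $U_k$ uniform on the unit ball, $W_k$ with density $c(1+|x|)^{-A}$, and $\vartheta_\xi$ uniform on $(-10^{-3},10^{-3})$, one for each of the finitely many frequencies used below. We write $\E$ for the expectation over these variables. Define
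$$
Z_k=\sum_{j=k}^{k_*}\delta_jU_j,\qquad Z_k'=\sum_{j=k}^{k_*}\delta_jW_j,\qquad Y_k=x+Z_k,\qquad V_k=Y_k+Z_k'.
$$
Then $|Z_k|\le2\delta_k$. The variables $Z_k'$, $Z_k+Z_k'$, and $V_k-V_{k'}$ for $k'>k$ have densities comparable to
\begin{equation}\label{dens}
\delta_k^{-n}(1+|y|/\delta_k)^{-A}.
\end{equation}
Indeed, each is a sum of independent terms $\delta_jX_j$, $j\ge k$, where $X_j$ has density comparable to $(1+|y|)^{-A}$. The first term gives the lower bound, since the rest is $O(\delta_k)$ with probability at least $1/2$. It also gives the upper bound for $|y|\le\delta_k$. If the sum equals $y$, then some $|\delta_jX_j|\ge2^{k-j-1}|y|$. So the density is at most $C\sum_j\delta_j^{A-n}2^{(j-k)A}|y|^{-A}\lesssim\delta_k^{A-n}|y|^{-A}$.

\subsection*{Bad scales}
For a finite set of frequencies $\Xi$ let
$$
b_{k,\Xi}=(\xi\cdot Z_k-\vartheta_\xi\bmod1)_{\xi\in\Xi}.
$$
Let $\|\zeta\|_{k,\Xi}$ be the $L^2$ distance from $e(\zeta\cdot Z_k)$ to the functions of $b_{k,\Xi}$. This quantity is even in $\zeta$. It is subadditive, because the best approximations are conditional expectations and so are bounded by $1$. It decreases as $\Xi$ grows. It also decreases in $k$, because $\|\zeta\|_{k+1,\Xi}$ is the distance from $e(\zeta\cdot Z_k)$ to the functions of $(b_{k,\Xi},U_k)$. For $\nu$ large,
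\begin{equation}\label{small}
\|\xi\|_{k,\Xi}\le\tfrac1{100}\ \text{ if }\xi\in\Xi,\qquad\|\zeta\|_{k+1,\Xi}\le\tfrac1{100}\ \text{ if }|\zeta|\le\sqrt n/\ell_k.
\end{equation}

Call $k$ \emph{bad for} $\Xi$ if $\|\zeta\|_{k,\Xi}\le3/4$ for some $\zeta$ with $1/(10\ell_k)\le|\zeta|\le\sqrt n/\ell_k$. We claim that
\begin{equation}\label{bad}
\#\{k:k\text{ is bad for }\Xi\}\lesssim\#\Xi.
\end{equation}
For such $k$ and $\zeta$, the function $F=\E[e(\zeta\cdot Z_k)\mid b_{k,\Xi}]$ satisfies $|F|\le1$ and $\E[e(\zeta\cdot Z_k)\overline F]\ge7/16$. The variable $e(\delta_k\zeta\cdot U_k)$ differs from $e(\zeta\cdot Z_k)$ by $O(2^{-\nu})$ and has mean $O(2^{-\nu})$, with constants depending only on $n$. We fix $\nu=\nu(n)$ so large that its covariance with $F$ is at least $1/4$ in modulus. By Pinsker's inequality, the mutual information of $U_k$ and $b_{k,\Xi}$ is then bounded below. This mutual information equals $\mathfrak h(b_{k,\Xi})-\mathfrak h(b_{k+1,\Xi})$, where $\mathfrak h$ is differential entropy on the torus $\mathbf T^\Xi$. These differences are nonnegative for all $k$, and $-\#\Xi\log500\le\mathfrak h(b_{k,\Xi})\le0$. This proves \eqref{bad}.

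\subsection*{The gain from one move}
We work on the product of $(\rn,dx)$ with the probability space. There each $Y_k$ is distributed according to Lebesgue measure, independently of the noises. Let $h_{k,\Xi}$ be the conditional expectation of $h(x)$ given $Y_k$ and $(\xi\cdot x+\vartheta_\xi\bmod1)_{\xi\in\Xi}$, or equivalently given $Y_k$ and $b_{k,\Xi}$. If $\widetilde Z_k$ is a conditionally independent copy of $Z_k$ given $b_{k,\Xi}$, then for fixed $x$
$$
\E\,h_{k,\Xi}=\E\,h(x+Z_k-\widetilde Z_k).
$$
This is the convolution of $h$ with a probability measure supported in $\{|y|\le4\delta_k\}$, whose Fourier transform is $1-\|\zeta\|_{k,\Xi}^2$.

A \emph{move at stage $k$} passes from $(k^-,\Xi^-)$ to $(k^+,\Xi^+)$, where $k\le k^-\le k^+\le k+1$ and $\Xi^-\subset\Xi^+$. Write $h^\pm$ and $\|\cdot\|_\pm$ for the corresponding objects, and set
$$
\gamma=h^+\log(h^+/h^-)-h^++h^-\ge\frac{(h^+-h^-)^2}{2(h^++h^-)},\qquad\Gamma(x)=\E\gamma.
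$$
Suppose that $\ell_s=\ell_k$ and that $\|\zeta\|_-^2-\|\zeta\|_+^2\ge10^{-3}$ on $\supp\wh{\phi_s}$. Then
\begin{equation}\label{gain}
d_s^2\,\mu(I_s)\lesssim\int\psi_s\Gamma\,dx.
\end{equation}
To see this, let $\widetilde\phi$ have Fourier transform $\wh{\phi_s}(\zeta)/(\|\zeta\|_-^2-\|\zeta\|_+^2)$. The derivatives of order $j$ of the denominator are $O(\ell_k^j)$, by the support property above. Hence $|\widetilde\phi|\lesssim|I_s|^{-1/2}\psi_s$. Since $\av{h,\phi_s}=\av{\E(h^+-h^-),\widetilde\phi}$, the Cauchy--Schwarz inequality gives
$$
|I_s||\av{h,\phi_s}|^2\lesssim\int\psi_s\Gamma\,dx\int\psi_s\E(h^++h^-)\,dx\lesssim\mu(I_s)\int\psi_s\Gamma\,dx.
$$

\subsection*{The total gain}
Consider a procedure which starts from $(0,\emptyset)$ and runs through the stages $k=0,\dots,k_*-1$. At stage $k$ it may add frequencies to the current set, then it \emph{refines} from $(k,\Xi_k)$ to $(k+1,\Xi_k)$, and then it may add more frequencies. All decisions at stage $k$ are functions of $V_0,\dots,V_k$. Let $\Xi_*$ be the final set, and let $I(k)$ be the dyadic cube of side $\ell_k$ containing $V_k$.

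Let $\V$ and $\V_h$ be the distributions of $(V_0,\dots,V_{k_*})$ when $x$ has measure $dx$ and $h\,dx$, respectively. Under both, the increments $V_j-V_{j+1}$, $j<k$, are independent of $V_k$ and have the same law. Under $\V$, each $V_k$ has Lebesgue distribution. By \eqref{dens}, for nonnegative functions $F$ of $V_0,\dots,V_k$,
\begin{equation}\label{vh}
\int F\,d\V_h\approx\int F\,\frac{\mu(I(k))}{|I(k)|}\,d\V.
\end{equation}
We claim that
\begin{equation}\label{budget}
\sum_k\int\sum_{\text{moves at stage }k}\Big(\frac1{|I(k)|}\int\psi_{I(k)}\Gamma\,dx\Big)d\V\lesssim H.
\end{equation}

With the current state $(k',\Xi)$ associate the $\si$-algebra generated by all the $W_j$, by $Y_0,\dots,Y_{k'}$, and by the phases observed so far. These $\si$-algebras increase, and each decision is measurable with respect to the one preceding it. The $W_j$ and the $U_j$ with $j<k'$ are independent of $(x,Z_{k'},\vartheta)$. So the conditional expectation of $h$ equals $h_{k',\Xi}$ on the event that the current set is $\Xi$. Therefore the integrals $\E\int\gamma\,dx$ telescope. By Jensen's inequality their sum is at most
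$$
\int h\log h-\int h_0\log h_0,
$$
where $h_0$ is the convolution of $h$ with the law of $Z_0$. As $h_0$ has integral $\|h\|_1$ and support of measure $O(|R|)$, this difference is $O(H)$.

For given sets $\Xi^\pm$, the function $\gamma$ of a move at stage $k$ depends only on $x$, $\vartheta$, and the $U_j$ with $j\ge k$. Let $q_k$ be the density of $Z_k'$, and use $V_k$ as a variable of integration in place of $Z_k'$. Then $\E\int\gamma\,dx$ becomes
$$
\int\!\!\int\E\big[q_k(V_k-x-Z_k)\,\gamma\big]\,dx\,d\V,
$$
where the sets $\Xi^\pm$ are now frozen inside the expectation. By \eqref{dens}, $q_k(V_k-x-Z_k)\approx\psi_{I(k)}(x)/|I(k)|$. This proves \eqref{budget}.

\subsection*{Conclusion}
Call a tile $s$ with $\ell_s=\ell_k$ \emph{visible} if $\|\xi\|_{k,\Xi_k}\le1/10$ for some $\xi\in\om_{s(r)}$. Suppose that $s$ is visible and $k$ is not bad for $\Xi_k$. By \eqref{lac}, \eqref{small}, and subadditivity, every $\zeta\in\supp\wh{\phi_s}$ satisfies
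$$
\|\zeta\|_{k,\Xi_k}\ge0.65,\qquad\|\zeta\|_{k+1,\Xi_k}\le0.11.
$$
So \eqref{gain} applies to the refinement. If $k$ is bad for $\Xi_k$, it is bad for $\Xi_*$, and we just use $\min(d_s,\eta)\le\eta$.

Choose at most one tile $s(I)$ for each $I$. Let $p_I$ be a lower bound for the probability that $s(I)$ is visible given $V_k$, valid for all values $V_k\in I$. Combining \eqref{bad}, \eqref{vh}, and \eqref{budget}, we obtain
\begin{equation}\label{master}
\sum_Ip_I\,\mu(I)\min(d_{s(I)},\eta)^2\lesssim H+\eta^2\int\#\Xi_*\,d\V_h.
\end{equation}
We shall also use that if $\ell_{s'}=\ell_{k'}>\ell_k=\ell_s$, then by \eqref{dens}
\begin{equation}\label{prob}
\mathbf P(V_{k'}\in I_{s'}\mid V_k)\gtrsim\psi_{s'}(c_s)\qquad\text{whenever }V_k\in I_s.
\end{equation}

To prove (i), add before the refinement at stage $k$ every $\xi$ with $(I(k),\xi)\in\mathcal L$. By \eqref{vh}, $\int\#\Xi_*\,d\V_h\lesssim\sum_{\mathcal L}\mu(I)$. If $s$ is covered by $(I_{s'},\xi)$, then either $I_s=I_{s'}$, or \eqref{prob} applies with $\psi_{s'}(c_s)\gtrsim1$. By \eqref{small} we may take $p_I\gtrsim1$ for covered tiles, and (i) follows from \eqref{master}.

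To prove (ii), proceed as follows after the refinement at stage $k$. As long as some $s\in P$ has $I_s=I(k)$, $d_s>\eta$, and $\|\zeta_s\|_{k+1,\Xi}>1/20$, add $\zeta_s$ to the current set $\Xi$. By \eqref{small}, for such a move $\|\zeta\|_-\ge0.04$ and $\|\zeta\|_+\le0.02$ on $\supp\wh{\phi_s}$. Hence \eqref{gain} applies to each addition, and \eqref{vh} and \eqref{budget} give
$$
\eta^2\int\#\Xi_*\,d\V_h\lesssim H.
$$
Let $s'$ attain the maximum defining $\kappa_s$, with $\ell_{s'}=\ell_{k'}$. If $V_{k'}\in I_{s'}$, then $\|\zeta_{s'}\|\le1/20$ from the end of stage $k'$ on. Since $\zeta_{s'}\in\om_{s(r)}$, the tile $s$ is then visible. By \eqref{prob} we may take $p_I\gtrsim\kappa_{s(I)}$, and (ii) follows from \eqref{master}. This proves Lemma \ref{ent}, and with it the upper bound in Theorem \ref{T2}.

\section{The proof of Theorem \ref{T1}}\label{sharp}

In this section constants do not depend on $p$. We use the following form of Rubio de Francia's extrapolation theorem \cite{Du,LPR}. If $\|T\|_{L^{p_0}(w)\to L^{p_0}(w)}\le[w]_{A_{p_0}}^b$ for all $w\in A_{p_0}$, then
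$$
\|T\|_{L^p\to L^p}\le C(n,p_0,b)\begin{cases}(p-1)^{-b(p_0-1)}&\text{when }1<p\le p_0,\\ p^b&\text{when }p\ge p_0.\end{cases}
$$
Theorem \ref{T2} with $p_0=3/2$ and $p_0=3$ therefore gives the upper bound in Theorem \ref{T1}. In the same way, the lower bound in Theorem \ref{T1} gives the last assertion of Theorem \ref{T2}. To prove that lower bound, we transfer a martingale from a torus to $\rn$ by rapidly increasing frequencies, as in \cite{Bo}.

For a dyadic cube $\om$ of side $2^t$, Poisson summation shows that $\sum_{\om_s=\om}\av{f,\phi_s}\phi_s$ is the Fourier multiplier with symbol
\begin{equation}\label{mult}
\big|\wh\phi\big(2^{-t}(\zeta-\zeta_s)\big)\big|^2.
\end{equation}
By Fatou's lemma, $C_{n,p}$ also bounds the operators built from all tiles with finitely many given frequency projections.

Let $1<p\le2$, $q=\lceil2/(p-1)\rceil$, and $\epsilon=q^{-1/2}$. Arrange $k=q(q+1)$ variables $y_j\in\mathbf T$ in $q$ consecutive blocks. Call the first $q$ indices of a block \emph{active} and the last its \emph{gate}. Let $g_0$ be a Fej\'er mean of $2\chi_{[0,1/2]}$ with $\int_0^{1/2}g_0\ge1-1/q$. To an active index attach the factor $1+\epsilon\cos2\pi y_j$, and to a gate the factor $g_0(y_j)$. Let $F_j$ be the product of the first $j$ factors. A factor $X$ has mean one, so $\int X^p\le(\int X^2)^{p-1}$. Hence
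$$
\|F_k\|_p^p\le\big((1+\epsilon^2/2)^{q^2}2^q\big)^{p-1}\lesssim1.
$$
Number by $m=1,\dots,q2^q$ the pairs $(b,\mathcal A)$, where $\mathcal A$ is a set of active indices in block $b$. Let $\mathcal K$ be the Fej\'er kernel of order $q2^{q+1}$. Then $\wh{\mathcal K}(m)\ge1/2$ for these $m$, and $\|\mathcal K\|_p\lesssim1$.

Let $\mathbf v\in\{0,1\}^n$ be such that the $r$th child of $[0,1)^n$ has corner $\mathbf v/2$. Choose $\zeta_*$ with $\wh\phi(\zeta_*)\ne0$, and put $\kappa=(\frac14,\dots,\frac14)-\mathbf v/2+\zeta_*$. Take integers $0<t_1<\dots<t_{k+1}$, and let $t_1$ and all the gaps tend to infinity. Set
$$
\xi^0=\sum_{j\le k}2^{t_j-1}\mathbf v,\qquad\xi^m=\xi^0+(m2^{t_{k+1}},0,\dots,0),\qquad y_j(x)=2^{t_j}\kappa\cdot x.
$$
With a fixed nonzero smooth $\Psi\ge0$ supported in the unit ball, let
$$
f(x)=\Psi(x)\,e(\xi^0\cdot x)\,F_k(y(x))\,\mathcal K(2^{t_{k+1}}x_1).
$$
No coordinate of $\kappa$ vanishes, so $(y(x),2^{t_{k+1}}x_1)$ becomes equidistributed in $\mathbf T^{k+1}$. Thus $\|f\|_p\lesssim1$ in the limit.

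Let $D$ contain, for each $m=(b,\mathcal A)$ and $j\in\mathcal A$, all tiles whose frequency projection has side $2^{t_j}$ and contains $\xi^m$. For these tiles $\xi^m\in\om_{s(r)}$, no other $\xi^{m'}$ lies in $\om_s$, and
$$
\zeta_s=\xi^m+2^{t_j}(\kappa-\zeta_*+o(1)).
$$
Expand $f$ into finitely many modulates of $\Psi$. The multiplier \eqref{mult} acts on each of them as multiplication by the value of its symbol, up to a uniform error $o(1)$. In the limit it keeps only the terms with frequency $m$ in $\mathcal K$, frequency $0$ in $y_i$ for $i>j$, and frequency $1$ in $y_j$. Indeed, for the frequencies $0$ and $-1$ in $y_j$, the points $\zeta_*-\kappa$ and $\zeta_*-2\kappa$ lie outside $[-1/10,1/10]^n$. So where $N(x)=\xi^m$,
\begin{equation}\label{out}
\cd_r(f)=\frac\epsilon2\,|\wh\phi(\zeta_*)|^2\,\wh{\mathcal K}(m)\,\Psi\,e(\xi^m\cdot x)\sum_{j\in\mathcal A}e(y_j)F_{j-1}+o(1).
\end{equation}

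Let $E_b\subset\mathbf T^k$ be the event that $b$ is the first block whose gate variable lies outside $[0,1/2]$. For $y(x)\in E_b$ put $N(x)=\xi^m$, where $m=(b,\mathcal A)$ and $\mathcal A$ consists of the active $j$ in block $b$ with $\cos2\pi y_j>0$. Elsewhere define $N$ arbitrarily. For $j$ active in block $b$,
$$
\int_{E_b}(\cos2\pi y_j)_+F_{j-1}\,dy=\frac1{2\pi}\Big(\int_0^{1/2}g_0\Big)^{b-1}\ge\frac1{8\pi}.
$$
There are $q^2$ active indices. Taking the real part of the sum in \eqref{out}, we find in the limit
\begin{equation}\label{low}
\int_{|x|\le1}|\cd_r(f)|\gtrsim\epsilon q^2=q^{3/2}.
\end{equation}
Hence $C_{n,p}\gtrsim(p-1)^{-3/2}$ for $1<p\le2$.

For large exponents repeat the construction with a single active index $j(b)$ in each block, with $\epsilon=1$, without $\mathcal K$, and with $N\equiv\xi^0$. Let $D$ consist of the tiles at all active scales whose frequency projection contains $\xi^0$. Again $\|f\|_p\lesssim1$, and \eqref{out} holds with $m=0$ and the sum over all active $j$. Pair this sum with the bounded function $\sum_b\chi_{E_b}e(y_{j(b)})$. The terms with $j\ne j(b)$ vanish on integrating in the later of the variables $y_j$, $y_{j(b)}$. The diagonal terms add up to at least $q/8$. So this operator has norm at least $cq$ on $L^p$. It is a multiplier with real symbol, so it has the same norm on $L^{p'}$. Thus $C_{n,p'}\gtrsim p'$, and Theorem \ref{T1} is proved.

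\section{Applications}

In dimension one, Lacey and Thiele \cite{LT} write the one-sided partial Fourier integrals as limits of averages of the dyadic sums with constant $N$, conjugated by translations, modulations, and dilations. These symmetries preserve $[w]_{A_p}$. Minkowski's inequality and Fatou's lemma therefore give the following improvement of \eqref{old}.

\begin{corollary}
Carleson's operator satisfies the upper bounds of Theorem \ref{T2}. In particular,
$$
\|\mathcal C\|_{L^2(w)\to L^2(w)}\lesssim[w]_{A_2}^{3/2}\log(e+[w]_{A_2}),
$$
and $\|\mathcal C\|_{L^p(w)\to L^p(w)}\le C_p[w]_{A_p}$ for $p\ge(3+\sqrt5)/2$.
\end{corollary}

Our lower bounds use the freedom to choose $D$, so they make no claim about $\mathcal C$ itself.

It is shown in \cite[Proposition 1]{GTT} that $\cd_r$ maps $L(\log L)^2$ locally into $L^1$. We can now identify the right power of the logarithm.

\begin{corollary}
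If $f$ is supported in a ball $\mathcal B$ of radius one, then
$$
\int_{\mathcal B}|\cd_r(f)|\lesssim1+\int_{\mathcal B}|f|\log^{3/2}(e+|f|)
$$
uniformly in $D$ and $N$. The exponent $3/2$ cannot be lowered.
\end{corollary}

\begin{proof}
The inequality follows from Theorem \ref{T1} by Yano's extrapolation theorem \cite{Ya}. The function in \eqref{low} has $\|f\|_p\lesssim1$, and so $\int|f|\log^b(e+|f|)\le C_bq^b$ for $b>0$. Letting $q\to\infty$ shows that $b\ge3/2$ is necessary.
\end{proof}

We have not been able to decide whether Theorem \ref{T2} holds with the power $\max(1,\frac3{2(p-1)})$ for every $p$. The loss for $2<p<(3+\sqrt5)/2$ comes from generations with $\Theta_Q$ close to $L$, the largest value that \eqref{A} permits. A bound $\Theta_Q\lesssim L^{9/10}$ would remove it, by the computation at the end of Section 2.

\end{document}
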